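\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Af}{\mathbb{A}_{\mathrm{f}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\diag}{diag}
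\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SL}{SL}

\title[Homology torsion of complex hyperbolic manifolds]{Exponential growth of homology torsion for complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed arithmetic complex hyperbolic manifold of simplest type and complex dimension \(n \ge 4\) has a sequence of finite covers in which the homology torsion grows exponentially with the volume, in all degrees from \(3\) to \(2n-4\) and at any prescribed prime. Hence the torsion bound of Bader, Gelander, and Sauer is sharp for complex hyperbolic manifolds of these dimensions. We also show that, for \(n \ge 2\), every finite abelian group is a direct summand of the homology of some finite cover in all degrees from \(1\) to \(2n-2\).
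\end{abstract}

\maketitle

\section{Introduction}

The homology of a negatively curved manifold is controlled by its volume. For Betti numbers, a linear bound is due to Gromov (\cite{BGS85}). Torsion is more delicate, and its growth in finite covers has been much studied since the work of Bergeron--Venkatesh (\cite{BV13}). The general upper bound is the following.

\begin{theorem}[\cite{BGS20}] \label{theorem: BGS}
Let \(M\) be a closed Riemannian manifold of real dimension other than \(3\), with sectional curvatures in \([-1,0)\). Then \(\log|\tors H_i(M;\Z)| \le C \vol(M)\) for all \(i\), where \(C\) depends only on the dimension.
\end{theorem}

Alexandrov (\cite{Ale25}) proved that this order of growth is attained by real hyperbolic manifolds in every dimension at least \(3\). It is natural to ask whether it is also attained in complex hyperbolic geometry. The two usual sources of exponential torsion are missing there. The proof in \cite{Ale25} uses virtual retractions, which are built from totally geodesic real hypersurfaces (\cite{BHW11}), and a complex hyperbolic manifold of complex dimension at least \(2\) has no such hypersurfaces. In abelian covers of link complements, exponential growth typically comes from non-cyclotomic factors of Alexander polynomials (\cite{SW02, Rai12}), but for a compact K\"ahler manifold all roots of the one-variable Alexander polynomials are roots of unity (\cite{BLW18}). For projective varieties, growth in degree one can be produced by maps onto orbifold curves (\cite{LL23}). We know of no such map on a closed complex hyperbolic manifold of complex dimension at least \(4\), and of no earlier sequence of these manifolds with exponential torsion growth in any degree.

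We answer the question in all complex dimensions \(n \ge 4\), and we can prescribe the torsion.

\begin{theorem} \label{theorem: main}
Let \(M\) be a closed arithmetic complex hyperbolic manifold of simplest type and complex dimension \(n \ge 4\), and let \(A\) be a finite abelian group. There are a finite cover \(X \to M\) and an epimorphism \(\phi \colon \pi_1(X) \to \Z\) such that, for every \(d \ge 1\), the \(d\)-fold cyclic cover \(X_d \to X\) defined by \(\phi\) has the following properties:
\begin{enumerate}
\item \(A^d\) is a direct summand of \(H_i(X_d;\Z)\) for all \(i = 3, \dots, 2n-4\);
\item \(b_i(X_d) \ge d\) for all \(i = 2, \dots, 2n-2\).
\end{enumerate}
\end{theorem}

Since \(\vol(X_d) = d\vol(X)\), both Theorem~\ref{theorem: BGS} and Gromov's bound are sharp in these degrees, up to a constant, within every commensurability class of simplest type. We make no claim about exponential torsion growth for \(n = 2, 3\), or in the degrees \(1\), \(2\), \(2n-3\), and \(2n-2\).

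Along exhausting congruence towers over \(M\), torsion is conjectured to grow subexponentially (\cite{BV13}). Theorem~\ref{theorem: main} shows that for general towers no rate can be attached to such a statement.

\begin{corollary} \label{corollary: towers}
Let \(M\) be as in Theorem~\ref{theorem: main}, and let \(g\) be a function with \(g(v)/v \to 0\) as \(v \to \infty\). There is a tower of finite covers \(M \leftarrow M_1 \leftarrow M_2 \leftarrow \cdots\) whose injectivity radii tend to infinity and such that \[\log|\tors H_i(M_k;\Z)| \ge g(\vol M_k) \quad \text{for all } k \text{ and all } i = 3, \dots, 2n-4.\]
\end{corollary}

Sun (\cite{Sun15}) proved that every finite abelian group is a direct summand of the first homology of a finite cover of any closed hyperbolic \(3\)-manifold. Chu and Groves (\cite{CG23}) extended this to more general \(3\)-manifolds and to certain real hyperbolic manifolds of higher dimension. These proofs also rest on virtual retractions. One step of our argument gives the complex hyperbolic counterpart, in every degree in which a closed oriented \(2n\)-manifold can have torsion.

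\begin{theorem} \label{theorem: prescribed}
Let \(M\) be a closed arithmetic complex hyperbolic manifold of simplest type and complex dimension \(n \ge 2\), and let \(A\) be a finite abelian group. There is a finite cover \(X \to M\) such that \(A\) is a direct summand of \(H_i(X;\Z)\) for all \(i = 1, \dots, 2n-2\).
\end{theorem}

As in \cite{Ale25}, the torsion in Theorem~\ref{theorem: main} comes from a submanifold \(W\) that has \(d\) disjoint lifts to the \(d\)-fold cyclic cover, and one has to show that the lifts contribute independent summands. In \cite{Ale25} this is done by retracting onto each lift. Here \(W\) is a non-degenerate component of the zero set of a holomorphic \(1\)-form, and independence follows from the splitting of vanishing homology in Lefschetz theory. The torsion in \(W\) is obtained from a virtually abelian quotient of the lattice, using the finiteness theorem of Llosa Isenrich and Py (\cite{LIP24}).

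\subsection*{Structure of the paper}

Section~\ref{section: preliminaries} fixes the arithmetic setting and provides the holomorphic \(1\)-forms that we need. In Section~\ref{section: main proof}, the results above are deduced from two lemmas. The first creates torsion and is proved in Section~\ref{section: torsion}. The second multiplies it in cyclic covers and is proved in Section~\ref{section: cyclic}.

\section{Preliminaries}
\label{section: preliminaries}

Homology has integer coefficients unless others are indicated. Dimensions of complex manifolds and varieties are complex dimensions. We write \(\mu_N \subset \CC^\times\) for the group of \(N\)-th roots of unity.

\subsection{Arithmetic complex hyperbolic manifolds of simplest type}

Let \(F \ne \Q\) be a totally real number field and \(E\) a totally imaginary quadratic extension of \(F\). Let \(n \ge 2\), and let \(h = \diag(a_0, \dots, a_n)\), with \(a_j \in F\), be a Hermitian form on \(E^{n+1}\). We assume that \(a_0 < 0\) and \(a_1, \dots, a_n > 0\) at one real place of \(F\), and that \(h\) is definite at all other real places. Let \(G = \SU(h)\), an algebraic group over \(F\), and let \(G(\cO_F) = G(F) \cap \SL_{n+1}(\cO_E)\). After rescaling the coordinates, the distinguished place embeds \(G(F)\) in \(\SU(n,1)\), which acts on the unit ball \(\BB^n \subset \CC^n\). The group \(G(\cO_F)\) is a cocompact lattice in \(\SU(n,1)\).

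By a \emph{level} we mean a torsion-free subgroup \(\Gamma\) of finite index in \(G(\cO_F)\); it need not be a congruence subgroup. A level acts freely on \(\BB^n\), and \(X(\Gamma) = \BB^n/\Gamma\) is a compact K\"ahler manifold. A closed complex hyperbolic manifold is \emph{arithmetic of simplest type} if it is finitely covered by some \(X(\Gamma)\).

For \(2 \le m \le n\), let \(\BB^m = \{z \in \BB^n \mid z_{m+1} = \dots = z_n = 0\}\), and let \(G_m = \SU(\diag(a_0, \dots, a_m)) \subseteq G\). For a level \(\Gamma\), put \[\Gamma^{(m)} = \Stab_\Gamma(\BB^m), \qquad X^m(\Gamma) = \BB^m/\Gamma^{(m)}.\] As \(\Gamma^{(m)}\) contains \(\Gamma \cap G_m(F)\), the quotient \(X^m(\Gamma)\) is a compact aspherical K\"ahler manifold with fundamental group \(\Gamma^{(m)}\).

Let \(\Af\) be the ring of finite adeles of \(F\), and \(\Af^v\) the same ring with a finite place \(v\) omitted. We use the following cases of weak and strong approximation (\cite[Chapter~7]{PR94}): \(G_m(F)\) is dense in \(G_m(\Af)\); \(G(F)\) is dense in \(\SU(n,1) \times G(F_v)\); and, if \(G(F_v)\) is not compact, then \(G(F)\) is dense in \(\SU(n,1) \times G(\Af^v)\).

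Let \(\cH\) be the space of holomorphic \(1\)-forms on \(\BB^n\) that are invariant under some congruence subgroup of \(G(\cO_F)\). These forms are closed, because they descend to compact K\"ahler manifolds. The action \(g\alpha = (g^{-1})^*\alpha\) of \(G(F)\) on \(\cH\) extends, by density, to a representation of \(G(\Af)\) in which every vector has an open stabiliser.

\begin{theorem}[\cite{Kaz77}; see also {\cite[Chapter~VIII]{BW00}}] \label{theorem: Kazhdan}
The space \(\cH\) is non-zero.
\end{theorem}

\subsection{Jets of holomorphic one-forms}

Let \(\fm_y\) be the maximal ideal in the ring of holomorphic germs at a point \(y\) of a complex manifold. The \emph{\(k\)-jet} at \(y\) of a closed holomorphic \(1\)-form is the class in \(\fm_y/\fm_y^{k+1}\) of its local primitive vanishing at \(y\). A vector space of such forms \emph{generates \(k\)-jets at \(y\)} if it maps onto \(\fm_y/\fm_y^{k+1}\). This is an open condition on \(y\), and it is inherited by the restrictions of the forms to a complex submanifold through \(y\).

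\begin{lemma} \label{lemma: dense}
A non-zero complex vector space \(V\) of closed holomorphic \(1\)-forms on \(\BB^n\) that is invariant under a dense subgroup of \(\SU(n,1)\) generates \(k\)-jets at every point, for every \(k\).
\end{lemma}

\begin{proof}
The jet map is continuous for locally uniform convergence and has a finite-dimensional target. So we may replace \(V\) by its closure, which is invariant under \(\PU(n,1)\), and work at the origin. The space \(\mathcal F\) of holomorphic functions \(f\) with \(df \in V\) is closed and invariant. Averaging over the rotations \(z \mapsto e^{i\theta}z\) against characters shows that \(\mathcal F\) contains the homogeneous components of its elements.

By transitivity, some element of \(\mathcal F\) has a non-zero linear component. Applying \(\operatorname{U}(n)\), we get \(z_1 \in \mathcal F\). For \(0 < a < 1\), there is an automorphism of \(\BB^n\) with first coordinate \[\frac{z_1 + a}{1 + a z_1} = a + (1 - a^2)\sum_{j \ge 1} (-a)^{j-1} z_1^j.\] Hence \(z_1^j \in \mathcal F\) for all \(j\). Applying \(\operatorname{U}(n)\) again, we get all powers of linear functions, and these span the polynomials.
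\end{proof}

We need forms twisted by a finite character. For \(N = k = 1\), the next lemma says that the Albanese map of a finite cover is an immersion, a result of Eyssidieux (see \cite[Section~3]{LIP24}).

\begin{lemma} \label{lemma: forms}
Let \(\Gamma\) be a level and let \(N, k \ge 1\). There are a level \(\Gamma' \subseteq \Gamma\) and a homomorphism \(\chi \colon \Gamma' \to \mu_N\) such that \(\chi(\Gamma' \cap G_2(F)) = \mu_N\) and, for every \(j \in \Z/N\Z\), the space \[V_j = \{\alpha \in H^0(\BB^n, \Omega^1) \mid \gamma^*\alpha = \chi(\gamma)^j \alpha \text{ for all } \gamma \in \Gamma'\}\] generates \(k\)-jets at every point of \(\BB^n\).
\end{lemma}

\begin{proof}
Put \(e = [G(\cO_F) : \Gamma]\) and \(N_1 = N \cdot e!\). Choose a prime \(\ell \equiv 1 \pmod{N_1}\) that splits completely in \(E\), and a place \(v\) of \(F\) over \(\ell\), such that all \(a_j\) are units at \(v\). Then \(G(F_v) \cong \SL_{n+1}(\Q_\ell)\), with \(G(\cO_v) = \SL_{n+1}(\Z_\ell)\) and with \(G_2(F_v)\) the upper left block \(\SL_3(\Q_\ell)\).

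The group \(G(F_v)\) acts non-trivially on \(\cH\). Otherwise a non-zero \(\alpha \in \cH\), which exists by Theorem~\ref{theorem: Kazhdan}, would be fixed by \(G(F_v) \times K^v\) for an open subgroup \(K^v\) of \(G(\Af^v)\). By strong approximation, it would then be fixed by a dense subgroup of \(\SU(n,1)\). This contradicts Lemma~\ref{lemma: dense} applied to the line \(\CC\alpha\).

Let \(u(x)\) be the elementary matrix with entry \(x\) in the first row and second column. The conjugates of \(u(\Q_\ell)\) generate \(G(F_v)\), so some compact subgroup \(U = u(\ell^{-s}\Z_\ell)\) acts non-trivially on \(\cH\). Thus \(U\) has an eigenvector \(\beta \in \cH\) with a non-trivial character \(\psi\). Let \(\zeta \in \Z_\ell\) be a primitive \(N_1\)-th root of unity, and put \[t = \diag(\zeta, 1, \zeta^{-1}, 1, \dots, 1) \in G_2(F_v).\] Since \(t u(x) t^{-1} = u(\zeta x)\), the vector \(t^i\beta\) is an eigenvector of \(U\) with character \(u(x) \mapsto \psi(u(\zeta^{-i}x))\). Distinct powers of \(\zeta\) differ by units of \(\Z_\ell\), so these \(N_1\) characters are distinct. The vectors \(t^i\beta\) therefore span the regular representation of \(\langle t \rangle\).

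Let \(K_v^0\) be a proper principal congruence subgroup of \(\SL_{n+1}(\Z_\ell)\) that fixes all \(t^i\beta\). Put \(K_v = K_v^0 \rtimes \langle t \rangle\), and let \(\chi_v \colon K_v \to \mu_{N_1}\) be an epimorphism with kernel \(K_v^0\). For every \(j\), the subspace \(\cH_j \subseteq \cH\) on which \(K_v\) acts by \(\chi_v^{-j}\) is non-zero. It is invariant under \[\Delta = G(F) \cap (K_v \times G(\Af^v)),\] which is dense in \(\SU(n,1)\) by weak approximation. By Lemma~\ref{lemma: dense}, each \(\cH_j\) generates \(k\)-jets everywhere.

The group \(\Delta_0 = \Delta \cap G(\cO_F)\) is a cocompact lattice. Take a compact subset of \(\BB^n\) whose \(\Delta_0\)-translates cover \(\BB^n\). Finitely many elements of each \(\cH_j\) generate \(k\)-jets on this set, and all of them are fixed by an open normal subgroup \(K^v\) of \(\prod_{w \ne v} G(\cO_w)\), the product being over finite places. The space of \(K^v\)-fixed vectors in \(\cH_j\) is \(\Delta_0\)-invariant, so it generates \(k\)-jets everywhere. Its elements satisfy \(\gamma^*\alpha = \chi_v(\gamma)^j\alpha\) for all \(\gamma\) in \(\Delta_1 = G(F) \cap (K_v \times K^v)\).

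By strong approximation for \(G_2\), we have \(\chi_v(\Delta_1 \cap G_2(F)) = \mu_{N_1}\). Hence \(\chi_v(\Gamma \cap \Delta_1 \cap G_2(F))\) has index at most \(e\) in \(\mu_{N_1}\), and so it contains \(\mu_N\). Take \(\Gamma' = \{\gamma \in \Gamma \cap \Delta_1 \mid \chi_v(\gamma) \in \mu_N\}\) and \(\chi = \chi_v|_{\Gamma'}\).
\end{proof}

\subsection{Isolated zeros and finiteness properties}

Let \(\cO\) be the ring of holomorphic germs at \(0 \in \CC^m\), and \(\fm\) its maximal ideal. For \(f \in \fm\), let \(J_f\) be the ideal generated by the partial derivatives of \(f\). The condition \(\dim \cO/(J_f + \fm^k) \ge k\) depends only on the \(k\)-jet of \(f\). It defines a closed algebraic subset \(Z_k \subseteq \fm/\fm^{k+1}\) that is independent of the choice of coordinates. The following fact goes back to Tougeron (\cite{Tou72}); we include the short proof.

\begin{lemma} \label{lemma: Tougeron}
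If the \(k\)-jet of \(f\) is not in \(Z_k\), then \(df\) has no zeros in a punctured neighbourhood of \(0\). Moreover, \(\codim Z_k \to \infty\) as \(k \to \infty\).
\end{lemma}

\begin{proof}
If \(\dim \cO/(J_f + \fm^k) < k\), then \(J_f + \fm^s = J_f + \fm^{s+1}\) for some \(s < k\). By Nakayama's lemma \(\fm^s \subseteq J_f\), so \(\dim \cO/J_f < k\). This proves the first claim. It also shows that \(Z_{k'}\) lies in the preimage of \(Z_k\) for \(k' \ge k\).

Let \(Z\) be an irreducible component of \(Z_k\), and let \(f\) be a polynomial of degree at most \(k\) that represents a point of \(Z\). The polynomial \(f + z_1^{k+1} + \dots + z_m^{k+1}\) has finitely many critical points, since its partial derivatives have leading terms \((k+1)z_i^k\). So for large \(k'\) its \(k'\)-jet lies in the preimage of \(Z\), which is irreducible, but not in \(Z_{k'}\). Hence \(\codim Z_{k'} > \codim Z_k\) for all large \(k'\).
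\end{proof}

\begin{theorem}[\cite{LIP24, BR88}] \label{theorem: finiteness}
Let \(Y\) be a compact aspherical K\"ahler manifold of dimension \(m \ge 2\), and let \(K\) be a normal subgroup of \(\pi_1(Y)\) with abelian quotient. Suppose that every non-zero class in \(H^1(Y;\R)\) that vanishes on \(K\) is represented by the real part of a holomorphic \(1\)-form with finitely many zeros. Then \(H_j(K)\) is finitely generated for \(j \le m-1\).
\end{theorem}

Indeed, by \cite[Theorem~6]{LIP24} all these classes lie in the Bieri--Neumann--Strebel--Renz invariant \(\Sigma^{m-1}(\pi_1(Y))\). By \cite[Theorem~B]{BR88}, the group \(K\) is then of type \(\mathrm{FP}_{m-1}\).

\section{Proof of Theorem~\ref{theorem: main}}
\label{section: main proof}

Fix \(G\) and a level \(\Gamma\) such that \(X(\Gamma)\) covers \(M\). We will find a finite cover \(X\) and complex submanifolds \(W \subset D \subset X\), where \(D\) is a totally geodesic hypersurface in \(X\) and \(W\) is an ample divisor in \(D\). The torsion is created in \(D\), passes to \(W\) by the Lefschetz hyperplane theorem, and passes from \(W\) to the cyclic covers of \(X\) with a shift of two in degree.

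\subsection{Creating torsion}

The first key lemma is proved in Section~\ref{section: torsion}.

\begin{lemma} \label{lemma: torsion}
Let \(\Gamma\) be a level, \(A\) a finite abelian group, and \(2 \le m \le n\). There is a level \(\Gamma' \subseteq \Gamma\) such that \(A\) is a direct summand of \(H_i(X^m(\Gamma'))\) for all \(i = 1, \dots, m-1\).
\end{lemma}

For a compact complex manifold \(Y\) of dimension \(m\), Poincar\'e duality and universal coefficients give
\begin{equation} \label{equation: duality}
\tors H_i(Y) \cong \tors H_{2m-1-i}(Y).
\end{equation}
So the case \(m = n\) of Lemma~\ref{lemma: torsion} proves Theorem~\ref{theorem: prescribed}.

\subsection{Multiplying torsion}

Let \(\alpha\) be a holomorphic \(1\)-form on a compact connected K\"ahler manifold \(X\). A \emph{nodal locus} of \(\alpha\) is a non-empty compact connected complex submanifold \(W\), contained in a smooth complex hypersurface \(D \subset X\), such that near every point of \(W\) there are holomorphic coordinates \((x, y, \dots)\) on \(X\) with \[\alpha = d(xy), \qquad D = \{x = 0\}, \qquad W = \{x = y = 0\}.\] In particular, \(W\) is a connected component of the zero set of \(\alpha\). Nothing is assumed about the other components. The second key lemma is proved in Section~\ref{section: cyclic}.

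\begin{lemma} \label{lemma: cyclic}
Let \(W\) be a nodal locus of a holomorphic \(1\)-form on \(X\). There are an epimorphism \(\phi \colon \pi_1(X) \to \Z\) and an integer \(c \ge 0\) such that \(H_{i-2}(W)^{d-c}\) is a direct summand of \(H_i(X_d)\) for all \(i\) and all \(d > c\). Here \(X_d\) is the \(d\)-fold cyclic cover defined by \(\phi\).
\end{lemma}

\subsection{The construction}

Let \(n \ge 4\). The matrix \(\sigma = \diag(1, \dots, 1, -1)\) normalises \(G(\cO_F)\) and acts on \(\BB^n\) by \(z_n \mapsto -z_n\), with fixed set \(\BB^{n-1}\). Apply Lemma~\ref{lemma: forms} with \(N = k = 1\), and intersect the resulting level with its conjugate by \(\sigma\). We may thus assume that \(\sigma\) normalises \(\Gamma\), and that the space \(V\) of \(\Gamma\)-invariant holomorphic \(1\)-forms generates \(1\)-jets everywhere.

The manifold \(X^{n-1}(\Gamma)\) is embedded in \(X(\Gamma)\). Indeed, suppose that \(\gamma \in \Gamma\) and that \(\gamma\BB^{n-1}\) meets \(\BB^{n-1}\). The element \(\sigma\gamma\sigma\gamma^{-1} \in \Gamma\) fixes the points of the intersection, so it is trivial. Hence \(\gamma\) commutes with \(\sigma\) and preserves \(\BB^{n-1}\). The same then holds for every level contained in \(\Gamma\).

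Along \(\BB^{n-1}\), the squared norm of \(dz_n\) in the complex hyperbolic metric is a constant multiple of \(1 - |z|^2\). The function \(-\log(1 - |z|^2)\) is strictly plurisubharmonic. So the conormal bundle of \(X^{n-1}(\Gamma)\) is positive, and hence ample.

Let \(V^- = \{\alpha \in V \mid \sigma^*\alpha = -\alpha\}\). At points of \(\BB^{n-1}\), a form \(\alpha \in V^-\) is a multiple of \(dz_n\), so it defines a section \(s(\alpha)\) of the conormal bundle. For \(\beta \in V\), the section \(s(\beta - \sigma^*\beta)\) is twice the \(dz_n\)-component of \(\beta\). Since \(V\) generates \(1\)-jets, the sections \(s(\alpha)\) have no common zero. By Bertini's theorem, we can fix \(\alpha \in V^-\) such that \(s(\alpha)\) is transverse to the zero section.

The primitive of \(\alpha\) on \(\BB^n\) that vanishes at the origin is odd in \(z_n\). So it equals \(z_n y\) for a holomorphic function \(y\), and \(s(\alpha) = y|_{\BB^{n-1}}\,dz_n\). By transversality, \(x = z_n\) and \(y\) are part of a coordinate system near every zero of \(s(\alpha)\).

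Now apply Lemma~\ref{lemma: torsion} with \(m = n-1\) to obtain a level \(\Gamma' \subseteq \Gamma\). Put \(X = X(\Gamma')\) and \(D = X^{n-1}(\Gamma')\), and let \(W \subset D\) be the zero set of the pullback of \(s(\alpha)\). It is a smooth ample divisor in \(D\), of dimension \(n-2\). By the Lefschetz hyperplane theorem, \[H_j(W) \cong H_j(D) \quad \text{for } j \le n-3.\] In particular \(W\) is connected, so it is a nodal locus of \(\alpha\) on \(X\). Moreover, \(A\) is a direct summand of \(H_j(W)\) for \(1 \le j \le n-3\), and by \eqref{equation: duality} for \(1 \le j \le 2n-6\).

Some form in \(V\) restricts non-trivially to \(W\), so \(b_1(W) > 0\). The powers of the K\"ahler class and the hard Lefschetz theorem then give \(b_j(W) > 0\) for all \(0 \le j \le 2n-4\).

Let \(\phi\) and \(c\) be given by Lemma~\ref{lemma: cyclic}. For \(d > c\), the group \(A^{d-c}\) is a direct summand of \(H_i(X_d)\) for \(3 \le i \le 2n-4\), and \(b_i(X_d) \ge d-c\) for \(2 \le i \le 2n-2\). Finally, replace \(X\) by \(X_{c+1}\), and \(\phi\) by the restriction of \(\phi/(c+1)\). Since \((c+1)d - c \ge d\), this proves Theorem~\ref{theorem: main}.

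\begin{proof}[Proof of Corollary~\ref{corollary: towers}]
Put \(M_0 = M\). By residual finiteness, \(M_{k-1}\) has a finite cover of injectivity radius at least \(k\). Apply Theorem~\ref{theorem: main} to this cover with \(A = \Z/2\Z\). Take \(M_k = X_d\), where \(d\) is so large that \(d\log 2 \ge g(d\vol X)\).
\end{proof}

\section{Proof of Lemma~\ref{lemma: torsion}}
\label{section: torsion}

It is easy to prescribe torsion in the homology of a group \(Q = L \rtimes \Z\), where \(L\) is a finitely generated free abelian group. For \(r \ge 1\), write \(Q_r = rL \rtimes \Z\). This is a subgroup of finite index in \(Q\), and it is isomorphic to \(Q\). An epimorphism onto \(Q\) need not split, even virtually. We first show that, under a finiteness assumption on the kernel, it virtually splits on chains modulo \(N\) in a range of degrees. This is enough to lift torsion summands.

\begin{lemma} \label{lemma: section}
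Let \(N, q \ge 1\), and let \(\rho \colon \pi \to Q\) be an epimorphism whose kernel \(K\) has \(H_j(K)\) finitely generated for \(j \le q\). Put \(\pi_r = \rho^{-1}(Q_r)\). Then there is \(r \ge 1\) such that, for \(i \le q\), every direct summand of \(H_i(Q_r)\) annihilated by \(N\) is isomorphic to a direct summand of \(H_i(\pi_r)\).
\end{lemma}

\begin{proof}
We first claim that, if \(B\) is a finite \(Q\)-module and \(j \ge 2\), then every class in \(H^j(Q_r;B)\) restricts to zero on \(Q_{r'}\) for some multiple \(r'\) of \(r\). We may assume that \(rL\) acts trivially on \(B\). Then \(H^s(rL;B) = \Hom(\bigwedge^s(rL), B)\), and for \(s \ge 1\) the restriction from \(rL\) to \(r|B|L\) is zero on this group. Consider the natural exact sequence \[0 \to H^1(\Z; H^{j-1}(rL;B)) \to H^j(Q_r;B) \to H^j(rL;B)^{\Z} \to 0.\] After \(r\) is multiplied by \(|B|\), our class lies in the left-hand term. After a second multiplication it vanishes, because \(j - 1 \ge 1\). This proves the claim.

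Put \(R = \Z/N\Z\). Let \(P_*\) be the reduction modulo \(N\) of a free \(\Z Q\)-resolution of \(\Z\); it is a free \(RQ\)-resolution of \(R\). Let \(C_*\) be obtained by applying \(R \otimes_{\Z K} -\) to a free \(\Z\pi\)-resolution of \(\Z\). This is a complex of free \(RQ\)-modules, and \(H_j(C_*) = H_j(K;R)\) is finite for \(j \le q\). The homomorphism \(\rho\) induces an augmentation-preserving chain map \(u \colon C_* \to P_*\).

We construct, for some \(r\), an augmentation-preserving \(RQ_r\)-linear chain map \(v \colon P_* \to C_*\) defined in degrees at most \(q+1\). The maps \(v_0\) and \(v_1\) exist because \(H_0(C_*) = R\). Suppose that \(v_0, \dots, v_j\) are defined, with \(1 \le j \le q\). The map \(v_j\partial\) takes values in the cycles of \(C_j\) and induces a cocycle \(P_{j+1} \to H_j(C_*)\). By the claim, after \(r\) is replaced by a multiple, this cocycle equals \(w\partial\) for an \(RQ_r\)-linear map \(w \colon P_j \to H_j(C_*)\). Lift \(w\) to a map into the cycles of \(C_j\), and subtract the lift from \(v_j\). The relation \(\partial v_j = v_{j-1}\partial\) is preserved, and \(v_j\partial\) now takes values in the boundaries. Since \(P_{j+1}\) is free, \(v_{j+1}\) can be defined.

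By the comparison theorem for resolutions, there are \(RQ_r\)-linear maps \(h_j \colon P_j \to P_{j+1}\) with \(uv - 1 = \partial h + h\partial\) in degrees at most \(q+1\). Let \(N'\) divide \(N\), and apply \(\Z/N'\Z \otimes_{RQ_r} -\). Every cycle \(z\) of degree at most \(q+1\) is then homologous to \(u(vz)\), and \(vz\) is a cycle. Therefore \[\rho_* \colon H_j(\pi_r; \Z/N'\Z) \to H_j(Q_r; \Z/N'\Z)\] is surjective for \(j \le q+1\).

Let \(i \le q\), and let \(x \in H_i(Q_r)\) have order \(N'\) dividing \(N\). Then \(x\) is the Bockstein image of a class in \(H_{i+1}(Q_r;\Z/N'\Z)\). Lift this class to \(\pi_r\) and apply the Bockstein map there. We obtain \(x' \in H_i(\pi_r)\) with \(\rho_*x' = x\) and \(N'x' = 0\). If \(A'\) is a direct summand of \(H_i(Q_r)\) annihilated by \(N\), we do this for the generators of a cyclic decomposition of \(A'\). The resulting homomorphism \(A' \to H_i(\pi_r)\) is a section of the composition \(H_i(\pi_r) \to H_i(Q_r) \to A'\).
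\end{proof}

We now prove Lemma~\ref{lemma: torsion}. We may assume that \(A \ne 0\). Write \(A = \bigoplus_{s=1}^a \Z/N_s\Z\) with \(N_s \ge 2\), let \(N\) be a common multiple of the \(N_s\), and put \(b = a + m\). By Lemma~\ref{lemma: Tougeron}, we can choose \(k\) such that \(Z_k\), taken in \(m\) variables, has codimension at least \(bN + m\). After passing to a smaller level, we may assume that the character \(\chi\) of Lemma~\ref{lemma: forms} is defined on \(\Gamma\) itself.

Put \(\Gamma_0 = \Ker\chi\) and \(\Theta = \Gamma/\Gamma_0 \cong \mu_N\). The group \(\Gamma^{(m)}\) maps onto \(\Theta\), because it contains \(\Gamma \cap G_2(F)\). The space \(V\) of holomorphic \(1\)-forms on \(X(\Gamma_0)\) is the direct sum of the spaces \(V_j\) of Lemma~\ref{lemma: forms}. By Hodge theory, \(\alpha \mapsto [\Re\alpha]\) is an isomorphism of \(\R\Theta\)-modules \(V \to H^1(\Gamma_0;\R)\).

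\subsection*{A family of forms with isolated zeros}

Let \(S\) be the unit sphere in \((\R\Theta)^b\). For \(\boldsymbol c \in S\) and \(\boldsymbol\alpha \in V^b\), write \(\boldsymbol c \cdot \boldsymbol\alpha = \sum_s c_s\alpha_s \in V\). Using the standard coordinates on \(\BB^m\), define \[\Psi \colon V^b \times S \times \BB^m \to \fm/\fm^{k+1}\] by sending \((\boldsymbol\alpha, \boldsymbol c, y)\) to the \(k\)-jet at \(y\) of the restriction of \(\boldsymbol c \cdot \boldsymbol\alpha\) to \(\BB^m\). A non-zero element of \(\R\Theta\) acts on some \(V_j\) as a non-zero scalar, and every \(V_j\) generates \(k\)-jets. So for fixed \(\boldsymbol c\) and \(y\) the map \(\Psi\) is linear and surjective in \(\boldsymbol\alpha\). In particular, \(\Psi\) is a submersion.

It follows that \(\Psi^{-1}(Z_k)\) is a finite union of submanifolds of real codimension at least \(2(bN+m)\). This exceeds the real dimension \(bN - 1 + 2m\) of \(S \times \BB^m\), so the projection of \(\Psi^{-1}(Z_k)\) to \(V^b\) has measure zero. The projection is also closed, since \(\Psi^{-1}(Z_k)\) descends to a closed subset of \(V^b \times S \times X^m(\Gamma_0)\), and the last two factors are compact. Hence we can choose \(\boldsymbol\alpha\) outside the projection with all classes \([\Re\alpha_s]\) rational.

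Let \(U \subseteq H^1(\Gamma_0;\Q)\) be the \(\Q\Theta\)-module generated by these classes. By Lemma~\ref{lemma: Tougeron}, for every \(\boldsymbol c \in S\) the restriction of \(\boldsymbol c \cdot \boldsymbol\alpha\) to \(X^m(\Gamma_0)\) has finitely many zeros. In particular it is non-zero, and so is the class of its real part. Therefore \(U \cong (\Q\Theta)^b\), and \(U \otimes \R\) injects into \(H^1(\Gamma_0^{(m)};\R)\).

\subsection*{A virtually abelian quotient}

Let \(K \subset \Gamma_0\) be the common kernel of the classes in \(U\). It is normal in \(\Gamma\); let \(\rho \colon \Gamma \to \Gamma/K\) be the projection. The group \(\Lambda = \Gamma_0/K\) is free abelian, and \(\Lambda \otimes \Q \cong U^* \cong (\Q\Theta)^b\). By the injectivity above, \(\Lambda' = \rho(\Gamma_0^{(m)})\) has finite index in \(\Lambda\). The real classes on \(\Gamma_0^{(m)}\) that vanish on \(K \cap \Gamma^{(m)}\) are exactly the restrictions of the classes in \(U \otimes \R\). Theorem~\ref{theorem: finiteness} now shows that
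\begin{equation} \label{equation: finiteness}
H_j(K \cap \Gamma^{(m)}) \text{ is finitely generated for } j \le m-1.
\end{equation}

Choose \(\tau \in \rho(\Gamma^{(m)})\) that maps to a generator of \(\Theta\). Then \(\tau^N\) is a \(\Theta\)-fixed element of \(\Lambda\). We may assume that it is non-trivial: otherwise, multiply \(\tau\) by a non-trivial \(\Theta\)-fixed element of \(\Lambda'\). Let \(P\) be a \(\Theta\)-invariant complement in \(\Lambda \otimes \Q\) to the line spanned by \(\tau^N\).

Consider the \(\Z\Theta\)-module \[L_A = \bigoplus_{s=1}^a \Z[x]/(1 + x + \dots + x^{N_s - 1}),\] on which \(\tau\) acts as multiplication by \(x\). It is free as an abelian group, and its group of coinvariants is \(A\). The module \(L_A \otimes \Q\) embeds in \((\Q\Theta)^a\) and has no non-zero fixed vectors, while the fixed subspace of \(P\) has dimension \(b - 1 \ge m\). Hence \(P\) contains a \(\Theta\)-invariant lattice \(L\) of full rank that has \(L_A \oplus \Z^m\) as a \(\Z\Theta\)-module direct summand, with \(\Theta\) acting trivially on \(\Z^m\). After scaling, we may assume that \(L \subseteq \Lambda'\).

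The group \(Q = \langle L, \tau \rangle\) is the semidirect product \(L \rtimes \Z\). It has finite index in \(\Gamma/K\) and is contained in \(\rho(\Gamma^{(m)})\). Its Wang sequence is \[0 \to \Bigl(\bigwedge\nolimits^{i} L\Bigr)_{\Theta} \to H_i(Q) \to \Bigl(\bigwedge\nolimits^{i-1} L\Bigr)^{\Theta} \to 0,\] and it splits because the last term is free abelian. The module \(\bigwedge^i L\) has \(L_A \otimes \bigwedge^{i-1}\Z^m\) as a direct summand. So \(A\) is a direct summand of \(H_i(Q) \cong H_i(Q_r)\) for all \(r\) and all \(1 \le i \le m-1\).

Finally, \(\pi = \Gamma^{(m)} \cap \rho^{-1}(Q)\) maps onto \(Q\) with kernel \(K \cap \Gamma^{(m)}\). By \eqref{equation: finiteness}, Lemma~\ref{lemma: section} applies with \(q = m-1\). It gives \(r\) such that \(A\) is a direct summand of \(H_i(\pi_r)\) for \(1 \le i \le m-1\). The group \(\Gamma' = \rho^{-1}(Q_r)\) is a level, and the stabiliser of \(\BB^m\) in \(\Gamma'\) is \(\pi_r\). Since \(X^m(\Gamma')\) is aspherical, this proves Lemma~\ref{lemma: torsion}.

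\section{Proof of Lemma~\ref{lemma: cyclic}}
\label{section: cyclic}

Let \(W\) be a nodal locus of \(\alpha\), and let \(Z \subset X\) be the whole zero set of \(\alpha\). The periods of \(\alpha\) may be dense in \(\CC\). We first make them discrete, by Tischler's approximation argument (\cite{Tis70}), without changing \(\alpha\) near \(Z\). We then use the classical decomposition of relative homology over critical values (see \cite[Section~5]{Lam81}).

\subsection*{A map onto a torus}

A local primitive of \(\alpha\) is locally constant on the analytic set \(Z\). So the local primitives that vanish on \(Z\) glue together near \(Z\). Hence \(\alpha\) is exact on a compact neighbourhood \(U\) of \(Z\), which we take to be a manifold with boundary. The kernel of \(H^1(X;\Q) \to H^1(U;\Q)\) has a basis represented by closed real \(1\)-forms \(\eta_1, \dots, \eta_r\) that vanish near \(Z\), and \([\alpha] = \sum_j c_j[\eta_j]\) for some \(c_j \in \CC\). Let \(\lambda\) be a smooth function that equals \(1\) near \(W\) and \(0\) near \(Z \setminus W\). Put \[\omega = \alpha + \sum_j \varepsilon_j\eta_j + \varepsilon\, d\lambda,\] where \(\varepsilon_j, \varepsilon \in \CC\) are small and \(c_j + \varepsilon_j \in \Q + i\Q\).

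The form \(\omega\) is closed, and it equals \(\alpha\) on a neighbourhood of \(Z\) that does not depend on the parameters. For \(x \notin Z\), the map \(\alpha_x \colon T_xX \to \CC\) is surjective. By compactness, the same holds for \(\omega_x\) if the parameters are small enough. The classes \([\Re\alpha]\) and \([\Im\alpha]\) are linearly independent over \(\R\), so we may assume the same for \(\omega\). The periods of \(\omega\) lie in \(\Q + i\Q\), and therefore they form a lattice \(\Pi \subset \CC\).

Integration of \(\omega\) gives a smooth map \[f \colon X \to T = \CC/\Pi\] that is surjective on fundamental groups and has critical set \(Z\). It is constant on each of the finitely many components of \(Z\). Varying \(\varepsilon\) moves \(f(W)\) relative to \(f(Z \setminus W)\), so we may assume that \(f(W) \notin f(Z \setminus W)\). By Ehresmann's theorem, \(f\) is a fibre bundle over the complement of its critical values. Its fibre \(\Phi\) is a closed manifold.

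Choose a basis \(e_1, e_2\) of \(\Pi\), and let \(\phi \colon \pi_1(X) \to \Z\) be the \(e_1\)-coordinate of \(f_*\). Then \(X_d\) is the pullback of the cover \(T_d = \CC/(d\Z e_1 + \Z e_2)\) of \(T\). Let \(f_d \colon X_d \to T_d\) be the lift of \(f\). Its regular fibre is \(\Phi\) for every \(d\).

\subsection*{The contribution of \(W\)}

Choose small disjoint closed squares in \(T\), with sides parallel to the axes, centred at the critical values. Let \(B\) be the square centred at \(f(W)\). Identify it with \([-\delta,\delta]^2 \subset \CC\), and let \(B^-\) be its left side.

On \(f^{-1}(B)\), the function \(\Re f\) has critical set \(W\). Near \(W\) it equals \(\Re(xy)\), so it is a Morse--Bott function of index \(2\). Its restrictions to the two faces \(\Im f = \pm\delta\) have no critical points, so it has a gradient-like vector field tangent to these faces. By Morse--Bott theory, \(f^{-1}(B)\) is obtained from \(f^{-1}(B^-)\), up to homotopy, by attaching the disc bundle of the negative bundle \(\nu^- \to W\) of the Hessian.

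The Hessian vanishes on the normal bundle of \(W\) in \(D = \{x = 0\}\), so \(\nu^-\) meets that bundle trivially. Hence \(\nu^-\) projects isomorphically onto the restriction to \(W\) of the normal bundle of \(D\) in \(X\). In particular, \(\nu^-\) is orientable. The Thom isomorphism gives
\begin{equation} \label{equation: Thom}
H_i(f^{-1}(B), f^{-1}(p)) \cong H_i(f^{-1}(B), f^{-1}(B^-)) \cong H_{i-2}(W)
\end{equation}
for any point \(p \in B^-\).

\subsection*{Independence of the lifts}

Let \(\Delta \subset T_d\) be a closed disc whose interior contains all lifts of all the squares, and put \(Y = f_d^{-1}(\Delta)\). Identify \(\Phi\) with the fibre over a point of \(\partial\Delta\). Join this point to a point \(p_{B'}\) on the left side of each lifted square \(B'\) by an arc in \(\Delta\). We choose the arcs so that they meet each other only at their common starting point, and meet the squares only at their endpoints.

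The disc deformation retracts onto the union of the arcs and the squares, and \(f_d\) is a fibre bundle outside the interiors of the squares. So the inclusion into \(Y\) of the preimage of this union is a homotopy equivalence. By excision, \[H_i(Y,\Phi) \cong \bigoplus_{B'} H_i(f_d^{-1}(B'), f_d^{-1}(p_{B'})).\] The square \(B\) has \(d\) lifts. By \eqref{equation: Thom}, the group \(H_{i-2}(W)^d\) is a direct summand of \(H_i(Y,\Phi)\).

It remains to compare \(H_i(Y,\Phi)\) with \(H_i(X_d)\). Let \(c_0\) be an integer such that every \(H_j(\Phi)\) can be generated by \(c_0\) elements. The torus \(T_d\) is obtained from \(\Delta\) by attaching two \(1\)-cells and one \(2\)-cell, and \(f_d\) is a fibre bundle over these cells. Hence every \(H_j(X_d,Y)\) can be generated by \(3c_0\) elements. By the exact sequences of the pairs, the same is true of the kernels and cokernels of both maps
\begin{equation} \label{equation: comparison}
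H_i(X_d) \longleftarrow H_i(Y) \longrightarrow H_i(Y,\Phi).
\end{equation}

For a finitely generated abelian group \(H\), a prime \(p\), and \(e \ge 0\), put \(r_e(H) = \dim_{\mathbb{F}_p} p^eH/p^{e+1}H\). For \(e \ge 1\), the multiplicity of \(\Z/p^e\Z\) in a decomposition of \(H\) into indecomposable groups is \(r_{e-1}(H) - r_e(H)\). Suppose that the kernel and cokernel of a homomorphism \(H \to H'\) can each be generated by \(c'\) elements. Then so can those of \(p^eH \to p^eH'\), and therefore \(|r_e(H) - r_e(H')| \le c'\). The ranks of \(H\) and \(H'\) also differ by at most \(c'\).

Apply this to both maps in \eqref{equation: comparison}, and put \(c = 12c_0\), a constant that does not depend on \(d\). The multiplicities of any indecomposable group, \(\Z\) or \(\Z/p^e\Z\), in \(H_i(X_d)\) and in \(H_i(Y,\Phi)\) differ by at most \(c\). If this group has multiplicity \(\kappa \ge 1\) in \(H_{i-2}(W)\), then its multiplicity in \(H_i(X_d)\) is at least \(d\kappa - c \ge (d-c)\kappa\). Thus \(H_{i-2}(W)^{d-c}\) is a direct summand of \(H_i(X_d)\), which proves Lemma~\ref{lemma: cyclic}.

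\end{document}
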